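\documentclass[11pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\brk}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Exact norms of discrete Riesz transforms]{Exact $\ell^p$ norms of the discrete Riesz transforms on the lattice $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ba\~nuelos, Kim and Kwa\'snicki conjectured that the Riesz kernels sampled on $\Z^d$ define operators of $\ell^p$-norm $\cot(\pi/(2p^*))$. Shao, Tang and Xu showed that this fails when $p$ is fixed and $d$ is large. We prove the conjecture on $\Z^2$ for all $1<p<\infty$. We also prove it in every dimension once $p^*$ is large enough, and show that the transition occurs at $\log p^*\sim\pi c_d$, where $c_d$ is the constant in the Riesz kernel. Finally, the conjectured value is correct near $p=2$ if and only if $d\le 11$. For $3\le d\le 11$ an intermediate range of exponents remains open.
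\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $1<p<\infty$ put
\[
p^*=\max\Bigl\{p,\frac p{p-1}\Bigr\},\qquad h_p=\cot\Bigl(\frac{\pi}{2p^*}\Bigr).
\]
Pichorides \cite{Pic} and Cole identified $h_p$ as the norm of the Hilbert transform $H$ on $L^p(\R)$. Each Riesz transform on $\R^d$ has the same norm, by the work of Iwaniec and Martin \cite{IM} and of Ba\~nuelos and Wang \cite{BW}. This paper asks when that value survives the restriction of the kernel to the lattice.

\subsection{The discrete Hilbert transform on $\Z$}
In dimension one the question goes back to M.~Riesz \cite{Riesz} and Titchmarsh. Ba\~nuelos and Kwa\'snicki \cite{BK} answered it: convolution with $1/(\pi n)$ has norm $h_p$ on $\ell^p(\Z)$. They factor this operator into a projection of a martingale transform and a probability kernel. Shifted one-dimensional kernels were recently treated by Long \cite{Long}, with noncommutative methods that are not used here.

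\subsection{The discrete Riesz transforms on $\Z^d$}
For $d\ge2$ and $k=1,\dots,d$ let
\[
R^{(k)}_{\dis}f(n)=c_d\sum_{m\in\Z^d\setminus\{0\}}\frac{m_k}{|m|^{d+1}}f(n-m),
\qquad c_d=\Gamma\bigl(\tfrac{d+1}2\bigr)\pi^{-\frac{d+1}2}.
\]
The norm $N_{d,p}=\|R^{(k)}_{\dis}\|_{\ell^p\to\ell^p}$ does not depend on $k$. Ba\~nuelos, Kim and Kwa\'snicki \cite{BKK} constructed two other discretizations of the Riesz transforms, both of norm $h_p$. For $R^{(k)}_{\dis}$ itself their main theorem gives
\begin{equation}\label{BKK}
h_p\le N_{d,p}\le h_p+C(d),
\end{equation}
and they conjectured that $N_{d,p}=h_p$ \cite[Conjecture 6.4]{BKK}. Shao, Tang and Xu \cite{STX} disproved this in high dimensions. They showed that $N_{d,p}\sim2c_d$ for fixed $p$ as $d\to\infty$, found the next term, and obtained \eqref{BKK} with $C(d)\sim2c_d$. Their explicit lower bound for $N_{d,2}$ exceeds $1$ from $d=15$ on. To our knowledge, $N_{d,p}$ has not been computed for any pair $(d,p)$ with $d\ge2$.

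Three questions remain. Is the conjecture true in some dimension $d\ge2$? In a given dimension, is it true for some exponents? In which dimension does it first fail on $\ell^2$?

To state the answers we need a measure of the mass that the kernel gains through sampling. Write $n=(t,x)\in\Z\times\Z^{d-1}$ and $K(n)=c_dt|n|^{-d-1}$, with $K(0)=0$. The integral of $K(t,\cdot)$ over $\R^{d-1}$ is $1/(\pi t)$. For $t\ge1$ set
\begin{equation}\label{et}
e_t=\sum_{x\in\Z^{d-1}}K(t,x)-\frac1{\pi t},\qquad\text{and let}\qquad
\sigma_d=2\sum_{t\ge1}e_t .
\end{equation}

\begin{theorem}\label{main}
Let $d\ge2$.
\begin{itemize}
\item[(i)] $N_{2,p}=h_p$ for all $1<p<\infty$.
\item[(ii)] There is an absolute constant $C$ such that
\begin{align}
N_{d,p}&=h_p\quad\text{if}\quad \log p^*\ge\tfrac\pi2\sigma_d+Cd\log d,\label{equal}\\
N_{d,p}&>h_p\quad\text{if}\quad \log p^*\le\tfrac\pi2\sigma_d-C.\label{strict}
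\end{align}
As $d\to\infty$ we have $\sigma_d\sim2c_d$ and, uniformly in $1<p<\infty$,
\begin{equation}\label{uniform}
N_{d,p}=h_p+\bigl(2c_d-\tfrac2\pi\log p^*\bigr)_++o(c_d).
\end{equation}
\item[(iii)] If $d\le11$, then $N_{d,p}=h_p$ for all $p$ in a neighborhood of $2$. If $d\ge12$, then $N_{d,p}>h_p$ for all $p$ in a neighborhood of $2$.
\end{itemize}
\end{theorem}

For (i) we use the discrete method of rotations of \cite{BKK}, but let the one-dimensional kernel depend on the direction, so that the average is exactly $K$. Each of these kernels is then factored through a probability kernel, as in \cite{BK} and \cite[Section 8]{BKK}. For (ii) and (iii) we view $K$ as a summable perturbation of a kernel of norm $h_p$. The perturbation is absorbed by a Dirichlet form and a remainder term in Pichorides' inequality.

\begin{remark}
The theorem does not decide every pair $(d,p)$. For $3\le d\le11$ it leaves open a compact set of exponents $p^*\in(2,\infty)$; see Conjecture \ref{conj}. For $d\ge12$ it leaves the window between \eqref{equal} and \eqref{strict}.
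\end{remark}

\section{Organization of the paper}
\begin{itemize}
\item Section \ref{prelim} recalls the method of rotations and studies the numbers $e_t$ and the multiplier of $K$.
\item Section \ref{plane} proves Theorem \ref{main}(i).
\item Section \ref{remainder} proves Pichorides' inequality with a remainder and transfers it to $\Z^d$.
\item Sections \ref{large} and \ref{near2} prove Theorem \ref{main}(ii) and (iii), respectively.
\end{itemize}

\section{Notation}
We write $T=R^{(1)}_{\dis}$, $N=N_{d,p}$, $p'=p/(p-1)$ and $u^{\brk r}=|u|^r\sign u$. Since $K$ is real and odd, we may assume that $p\ge2$ and that functions are real-valued. The lower bound $N\ge h_p\ge 1$ from \eqref{BKK} is used throughout. The letter $C$ denotes positive absolute constants that may vary between occurrences. All decimal numbers below come from evaluating explicit expressions.

Let $\Lambda(y)=\prod_j(1-|y_j|)_+$. For $a,x\in\R^{d-1}$ and $t\ne0$ put
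\[
q(a)=\pi c_d(1+|a|^2)^{-\frac{d+1}2},\qquad q_t(x)=|t|^{1-d}q(x/t).
\]
These are probability densities, and $K(t,x)=q_t(x)/(\pi t)$.

\section{Preliminaries}\label{prelim}

\subsection{The method of rotations}
The following construction is from \cite[Section 10]{BKK}. Given $a\in\R^{d-1}$ and $b\in[0,1)^{d-1}$, the \emph{fibers}
\[
\{(t,\lfloor at+b\rfloor+l):t\in\Z\},\qquad l\in\Z^{d-1},
\]
partition $\Z^d$ into copies of $\Z$. A kernel $k$ on $\Z$ acts by convolution on each fiber.

\begin{lemma}\label{rot}
The average of this operator over $b$ is convolution with $k(t)\Lambda(x-ta)$. Hence, if $(k_a)$ is a measurable family of kernels of norm at most $h_p$ on $\ell^p(\Z)$, then
\[
\int_{\R^{d-1}}k_a(t)\Lambda(x-ta)q(a)\,da
\]
has norm at most $h_p$ on $\ell^p(\Z^d)$.
\end{lemma}

\begin{proof}
For uniform $b$, the coordinates of $\lfloor a(s+t)+b\rfloor-\lfloor as+b\rfloor$ are independent. The $j$th lies in $\{\lfloor ta_j\rfloor,\lfloor ta_j\rfloor+1\}$ and has mean $ta_j$. So this vector equals $x$ with probability $\Lambda(x-ta)$. The second claim is Minkowski's inequality.
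\end{proof}

\subsection{The excess mass}
Let $\Theta(s)=\sum_{j\in\Z}e^{-\pi sj^2}$, so that $\Theta(1/s)=\sqrt s\,\Theta(s)$. As in \cite{STX}, we start from
\begin{equation}\label{gauss}
K(n)=t\int_0^\infty e^{-\pi s|n|^2}s^{\frac{d-1}2}\,ds .
\end{equation}
Summing over $x$, and then substituting $s=|j|e^u/t$ in the $j$th term, gives
\begin{equation}\label{etheta}
e_t=t\int_0^\infty e^{-\pi st^2}\bigl(\Theta(1/s)^{d-1}-1\bigr)ds
=\sum_{j\in\Z^{d-1}\setminus\{0\}}|j|\int_\R e^{u-2\pi t|j|\cosh u}\,du .
\end{equation}
Thus $e_t$ increases with $d$, and
\begin{equation}\label{decay}
0<e_{t+1}\le e^{-2\pi}e_t .
\end{equation}

\begin{lemma}\label{mass}
As $d\to\infty$ we have $e_1\sim c_d$, $e_2=o(c_d)$ and $\sigma_d\sim2c_d$. The number $\lambda_d=2\pi\sum_{t\ge1}te_t$ is less than $1$ for $d\le11$ and greater than $1$ for $d\ge12$.
\end{lemma}

\begin{proof}
For $s\ge\log d$ we have $\Theta(s)^{d-1}=1+o(1)$ uniformly. For $s\le\log d$ we have $\Theta(1/s)\le1+\sqrt{\log d}$. Hence
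\[
e_t\le(1+o(1))c_dt^{-d}+(1+\sqrt{\log d})^d .
\]
The last term is $o(c_d)$ by Stirling's formula, and $e_1\ge c_d-1/\pi$. With \eqref{decay} this proves the first assertion.

Let $I(z)=\int_1^\infty s^5e^{-zs}ds=120z^{-6}e^{-z}\sum_{j=0}^5z^j/j!$. Then
\[
I(\pi)\approx0.11248,\qquad I(2\pi)\approx7.827\cdot10^{-4},\qquad I(3\pi)\approx1.579\cdot10^{-5}.
\]
The function $\Theta(s)^{10}-1$ is a power series in $e^{-\pi s}$ with nonnegative coefficients and no constant term. Since $\Theta(1)^{10}<2.292$, it is at most $30e^{-\pi s}$ for $s\ge1$. Also $\int_0^1e^{-\pi(s+1/s)}ds\le\int_0^\infty e^{-2\pi\cosh u}du\le\frac12e^{-2\pi}$. Splitting \eqref{etheta} at $s=1$, we get for $d=11$
\[
e_1\le15e^{-2\pi}+I(\pi)+30I(2\pi)-e^{-\pi}/\pi<0.151 .
\]
So $\lambda_{11}\le2\pi e_1(1-e^{-2\pi})^{-2}<0.96$.

For $d=12$ we keep only $s\ge1$ and use $\Theta(s)^{11}\ge1+22e^{-\pi s}+220e^{-2\pi s}$. Since $e^{-\pi s}\le e^{-\pi}s^{-\pi}$, we have $\int_0^1s^{11/2}e^{-\pi s}ds\le e^{-\pi}/(\frac{13}2-\pi)$. With $c_{12}\approx0.16894$ this gives
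\[
e_1\ge c_{12}-\frac{e^{-\pi}}{\frac{13}2-\pi}+22I(2\pi)+220I(3\pi)-\frac{e^{-\pi}}\pi>0.162>\frac1{2\pi}.
\]
Monotonicity in $d$ finishes the proof.
\end{proof}

\subsection{The multiplier}
Write $\sum_nK(n)e^{-in\cdot\xi}=-im(\xi)$ for $\xi\in[-\pi,\pi]^d$. The function $m$ is odd in $\xi_1$ and even in the other variables.

\begin{lemma}\label{mult}
The function $m$ is continuous away from $0$, and $m(\xi)=\xi_1/|\xi|+O(|\xi_1|)$ with a constant depending on $d$. For $0<\xi_1\le\pi$,
\begin{equation}\label{axis}
0\le m(\xi)\le m(\xi_1,0)=1-\frac{\xi_1}\pi+2\sum_{t\ge1}e_t\sin t\xi_1\le1-\frac{1-\lambda_d}\pi\,\xi_1 .
\end{equation}
Consequently $N_{d,2}=1$ for $d\le11$ and $N_{d,2}>1$ for $d\ge12$.
\end{lemma}

\begin{proof}
By \eqref{gauss} and Poisson summation,
\[
m(\xi)=-\int_0^\infty\vartheta_s'(\xi_1)\prod_{j\ge2}\vartheta_s(\xi_j)\frac{ds}{\sqrt s},\qquad
\vartheta_s(u)=\sqrt s\sum_{l\in\Z}e^{-\pi sl^2}\cos lu=\sum_{l\in\Z}e^{-\frac{(u+2\pi l)^2}{4\pi s}} .
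\]
Use the first series for $s\ge1$ and the second for $s\le1$. In the latter range, the term with all indices zero contributes $\xi_1/|\xi|$ plus a smooth function. All other contributions are smooth on the cube. As they are odd in $\xi_1$, the first claim follows.

By Jacobi's product formula, $\vartheta_s$ is positive and decreasing on $[0,\pi]$. This gives the first two inequalities in \eqref{axis}. The equality follows from \eqref{etheta}, and the last inequality from $\sin u\le u$. Finally, $m(u,0)=1+(\lambda_d-1)u/\pi+o(u)$ as $u\downarrow0$, and Lemma \ref{mass} applies.
\end{proof}

\section{The two-dimensional case}\label{plane}

\subsection{Perturbations of the discrete Hilbert transform}

\begin{proposition}\label{oneD}
Let $k$ be an odd kernel on $\Z$ with $k(t)=(1+\eps_t)/(\pi t)$ for $t\ge1$. Suppose that $\eps_t=\gamma t^{-2}+\delta_t$ for $t\ge2$, where
\[
-\tfrac15\le\gamma\le\tfrac14,\qquad|\delta_2|\le0.019,\qquad|\delta_t|\le0.41\,t^{-4}\quad(t\ge3).
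\]
Suppose also that $-0.7\le\eps_1\le0.24$, and that $\eps_1\le\frac16$ if $\gamma<0$. Then $k$ has norm at most $h_p$ on $\ell^p(\Z)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a reference multiplier.} In this proof Fourier transforms are taken with $e^{-2\pi ix\xi}$. The function
\[
\mu(x)=\int_0^\infty\frac{2(y^2e^{-y})'}{y^2+4\pi^2x^2}\,dy
\]
is nonnegative, by integration by parts. Its Fourier transform is
\[
\widehat\mu(\xi)=\int_0^\infty(2-y)e^{-y(1+|\xi|)}dy=1-\frac{\xi^2}{(1+|\xi|)^2},
\]
so it is a probability density. Extend a sequence to a function that is constant on unit intervals, convolve with $\mu$, apply $H$, and average over the same intervals. The resulting operator on $\ell^p(\Z)$ has norm at most $h_p$. For $0<\xi<1$ its multiplier is $-i$ times the telescoping sum
\[
\frac{\sin^2\pi\xi}{\pi^2}\sum_{j\in\Z}\sign(\xi+j)\frac{\widehat\mu(\xi+j)}{(\xi+j)^2}
=\frac{\sin^2\pi\xi}{\pi^2}\Bigl(\frac1{\xi^2}-\frac1{(1-\xi)^2}\Bigr)=\frac z{\Omega(z)},
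\]
where $z=1-2\xi$ and
\[
\Omega(z)=\frac{\pi^2(1-z^2)^2}{16\cos^2(\pi z/2)}=\frac{\pi^2}{16}\prod_{l=3,5,\dots}\Bigl(1-\frac{z^2}{l^2}\Bigr)^{-2}=\sum_{j\ge0}\omega_jz^{2j}.
\]
The sequence $(\omega_j)$ is positive and log-concave, being a limit of convolutions of geometric sequences. One computes $\Omega(1)=\Omega'(1)=1$ and
\[
\omega_0\approx0.61685,\quad\omega_1\approx0.28832,\quad\omega_2\approx0.07643,\quad\omega_3\approx0.01532 .
\]
The multiplier of $k$ is the product of $-iz/\Omega(z)$ and
\[
\Phi(z)=\Omega(z)\Bigl(1+2\sum_{t\ge1}(-1)^{t+1}\eps_t\frac{\sin\pi tz}{\pi tz}\Bigr).
\]
The function $\Phi$ is continuous and even, and $\Phi(1)=1$. As a function of $\xi$ it has Fourier coefficients $P(n)=(-1)^n\int_0^1\Phi(z)\cos\pi nz\,dz$. It suffices to show that $P(n)\ge0$ for $n\ge0$, because then $P$ is a probability kernel.

\emph{Step 2: a formula for $P$.} For a smooth odd function $F$ and $n\ge1$ put
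\[
s_n(F)=\pi n(-1)^{n+1}\int_0^1F(z)\sin\pi nz\,dz=\int_0^1F'(z)\bigl(1-\cos\pi n(1-z)\bigr)dz .
\]
Integration by parts gives $s_n(F)=F(1)-s_n(F'')/(\pi n)^2$. If $F$ has nonnegative Taylor coefficients and radius of convergence greater than $1$, it follows that
\begin{equation}\label{sn}
\max\{0,\,F(1)-F''(1)/(\pi n)^2\}\le s_n(F)\le F(1).
\end{equation}
Keeping the first three terms of $\Omega'$ and using the recursion, we find
\begin{equation}\label{sOmega}
s_1(\Omega')>0.715,\qquad s_n(\Omega')>0.88\quad(n\ge2).
\end{equation}

Let $b=\pi^4/32\approx3.04403$ and $Z(z)=\Omega(z)/z-(b/\pi)\cot(\pi z/2)$. The poles at $0$ cancel and the Taylor coefficients of $Z$ are nonnegative. Moreover $Z(1)=1$ and $Z''(1)=\pi^2/6+\frac12<\pi^2/4$. Define an odd sequence by $u_j=s_j(Z)/j$ for $j\ge1$. By \eqref{sn},
\[
\frac1j-\frac1{4j^3}\le u_j\le\frac1j\qquad(j\ge1).
\]
Since $\int_0^1\cot(\pi z/2)\sin\pi jz\,dz=\sign j$, we have
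\begin{equation}\label{Sj}
\pi\int_0^1\frac{\Omega(z)}z\sin\pi jz\,dz=b\sign j+(-1)^{j+1}u_j .
\end{equation}
As $|\eps_t|\le1/(3t^2)$ for $t\ge2$, this already gives
\[
P(0)\ge\omega_0+\frac{\omega_1}3-\frac{2(b+1)}{\pi^2}\sum_{t\ge1}\frac{|\eps_t|}t>0.71-0.82\cdot0.77>0 .
\]
For $n\ge1$, \eqref{Sj} gives $\pi^2n^2P(n)=s_n(\Phi')=s_n(\Omega')+\sum_t\eps_t\Pi_t(n)$, where
\[
\Pi_t(n)=\frac{n^2}t\Bigl((-1)^{n+t+1}b\bigl(1+\sign(t-n)\bigr)+u_{t+n}+u_{t-n}\Bigr).
\]
The bounds on $u_j$ yield
\begin{equation}\label{Pi}
\begin{aligned}
-\frac{2n^2}{n^2-t^2}-\frac1{27}\le\Pi_t(n)&\le0&&(t<n),\\
-bn+\frac{15}{32}\le\Pi_t(n)&\le0&&(t=n),\\
0\le\Pi_t(n)+(-1)^{n+t}\frac{2bn^2}t&\le\frac{2n^2}{t^2-n^2}&&(t>n).
\end{aligned}
\end{equation}

\emph{Step 3: positivity.} Write $\pi^2n^2P(n)=M_n(\gamma,\eps_1)+E_n$, where
\[
M_n(\gamma,\eps_1)=s_n(\Omega')+\eps_1\Pi_1(n)+\gamma W_n,\quad
W_n=\sum_{t\ge2}\frac{\Pi_t(n)}{t^2},\quad E_n=\sum_{t\ge2}\delta_t\Pi_t(n).
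\]
We have $\sum_{t\ge4}t^{-4}<0.00748$ and $\sum_{t\ge4}(t-1)t^{-4}<0.0326$. With \eqref{Pi} this gives the following upper bounds.
\[
\begin{array}{c|c|c|c|c}
n&|\Pi_2(n)|&|\Pi_3(n)|&|\Pi_t(n)|,\ t\ge4&|E_n|\\\hline
1&3.72&2.28&1.66&0.088\\
2&5.62&9.72&6.76&0.177\\
3&3.64&8.67&16.3&0.164\\
\ge4&2.71&4.61&7.1(t-1)&0.170
\end{array}
\]

For $n=1$, \eqref{Pi} gives $-2.576\le\Pi_1(1)\le0$ and $0\le W_1\le0.81$. If $\gamma\ge0$, then $M_1\ge0.715-0.24\cdot2.576>0.096$. If $\gamma<0$, then $M_1\ge0.715-2.576/6-0.81/5>0.12$. So $P(1)>0$.

Let $n\ge2$, so that $-2.71\le\Pi_1(n)\le0$. The choice $\eps_t=1/(4t^2)$ for all $t\geq 1$ corresponds to
\[
\Phi_0(z)=\Omega(z)\Bigl(1+\frac{\pi^2}{24}(1-z^2)\Bigr),
\]
so $M_n(\frac14,\frac14)=s_n(\Phi_0')$. The coefficient of $z^2$ in $\Phi_0$ is less than $0.154$. For $j\ge2$ the coefficient of $z^{2j}$ is negative, because $\omega_j/\omega_{j-1}\le\omega_2/\omega_1<0.27<\pi^2/(24+\pi^2)$. Hence \eqref{sn} gives
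\[
0.1775<1-\pi^2/12=\Phi_0'(1)\le M_n(\tfrac14,\tfrac14)<0.308 .
\]
Also $M_n(0,\frac14)>0.2$ by \eqref{sOmega}. Since $M_n$ is affine in $\gamma$ and nonincreasing in $\eps_1$, we get $M_n>0.1775$ when $\gamma\ge0$. The upper bound above shows that $W_n\le4(0.308-0.88)+2.71<0.43$. So for $\gamma<0$ we have $M_n\ge0.88-2.71/6-0.43/5>0.3$. In both cases $P(n)>0$.
\end{proof}

\subsection{An exact representation of the kernel}
Now let $d=2$, so that $q(a)=\frac12(1+a^2)^{-3/2}$.

\begin{proposition}\label{deconv}
There are measurable functions $\eps_t$ on $\R$, $t\ge1$, such that $(\eps_t(a))_{t\ge1}$ satisfies the hypotheses of Proposition \ref{oneD} for every $a$, and
\begin{equation}\label{match}
\int_\R\bigl(1+\eps_t(y/t)\bigr)\Lambda(x-y)q_t(y)\,dy=q_t(x),\qquad x\in\Z .
\end{equation}
\end{proposition}

\begin{proof}
Direct differentiation gives
\[
\gamma(a):=-\frac{q''(a)}{12q(a)}=\frac{1-4a^2}{4(1+a^2)^2}\in\Bigl[-\frac15,\frac14\Bigr],\qquad
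\frac{q^{(4)}(a)}{q(a)}=45\,\frac{8a^4-12a^2+1}{(1+a^2)^4}.
\]
The last fraction has modulus at most $1$, and at most $\frac12$ for $|a|\ge1$. For given $t$ and $x$ put
\[
\phi(y)=\frac{q_t(x+y)+q_t(x-y)}{2q_t(x)},\qquad|y|\le1 .
\]
The integrals of $\Lambda$ and $y^2\Lambda$ are $\frac34$ and $\frac5{96}$ over $|y|<\frac12$. Over $|y|>\frac12$ they are $\frac14$ and $\frac{11}{96}$.

\emph{The case $t\ge2$.} We take $\eps_t(y/t)=\gamma(y/t)t^{-2}+w_j$ for $y\in[j-\frac12,j+\frac12)$. Then \eqref{match} becomes the tridiagonal system
\begin{equation}\label{system}
\sum_jw_j\int_{j-1/2}^{j+1/2}\Lambda(x-y)q_t(y)\,dy=r_t(x),\qquad
r_t=q_t-\Lambda*\bigl(q_t-\tfrac1{12}q_t''\bigr).
\end{equation}
We have $-3t^{-2}\phi\le\phi''\le2.4t^{-2}\phi$. Sturm comparison gives
\[
1-1.5y^2t^{-2}\le\cos(\sqrt3\,y/t)\le\phi(y)\le\cosh(\sqrt{2.4}\,y/t)\le1+1.3y^2t^{-2}.
\]
So in row $x$ the diagonal entry exceeds the sum of the other two by at least $(\frac12-0.228t^{-2})q_t(x)$, and that sum is less than half the diagonal entry. The Jacobi iteration, which solves row $x$ for $w_x$, is therefore a contraction on $\ell^\infty$. Its fixed point satisfies
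\begin{equation}\label{wbound}
\|w\|_\infty\le\bigl(\tfrac12-0.228t^{-2}\bigr)^{-1}\sup_{x\in\Z}|r_t(x)|/q_t(x).
\end{equation}

The function $r_t$ is the error in Numerov's rule. Indeed, $r_t=\nu*q_t^{(4)}$ with $\nu=\Lambda^3/72-\Lambda^5/120\ge0$ (pointwise powers), as one sees by differentiating $\nu$ four times. Here $\int\nu=1/240$ and $\int y^2\nu<1/2400$. Hence
\begin{equation}\label{rbound}
\frac{|r_t(x)|}{q_t(x)}\le\frac{45}{t^4}\int\nu\phi\le\frac3{16t^4}\Bigl(1+\frac{0.13}{t^2}\Bigr).
\end{equation}
For $t\ge3$, \eqref{wbound} and \eqref{rbound} give $\|w\|_\infty\le0.41t^{-4}$.

Let $t=2$. For $|x|\ge3$ the bound \eqref{rbound} improves by a factor $\frac12$, to less than $0.0061$. For $|x|\le2$ we use $r_2=q_2-\Delta\bigl(\frac12\sqrt{4+x^2}-\frac1{12}q_2\bigr)$, where $\Delta$ is the second central difference. The values of $r_2/q_2$ at $|x|=0,1,2$ are approximately $0.00832$, $-0.00489$ and $-0.00297$. Thus $\|w\|_\infty\le0.0084/0.443<0.019$.

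\emph{The case $t=1$.} Let $\eps_1(a)$ equal $0.24$, $w_0$, $w_1$ when $|a|$ lies in $[0,\frac12]$, $(\frac12,\frac45]$, $(\frac45,\frac32]$, respectively. For $j\ge2$ let it equal $w_j$ when $|a|\in(j-\frac12,j+\frac12]$. By symmetry we need \eqref{match} only for $x\ge0$. The functions $q(a)$ and $aq(a)$ have primitives $a/(2\sqrt{1+a^2})$ and $-1/(2\sqrt{1+a^2})$. With coefficients rounded to three decimals, the equations for $x=0,1,2$ read
\begin{align*}
w_0&=0.059-0.135w_1,\\
w_1&=-0.464-0.663w_0-0.101w_2,\\
w_2&=-0.209-0.384w_1-0.076w_3 .
\end{align*}
On $[2,\infty)$ we have $0\le q''\le1.8q$. So $1\le\phi(y)\le1+1.05y^2$ for $x\ge3$, and equation $x$ takes the form
\[
w_x=-\rho_x-\alpha_xw_{x-1}-\beta_xw_{x+1},\qquad
0\le\rho_x\le\tfrac14,\quad\alpha_x,\beta_x\ge0,\quad\alpha_x+\beta_x\le\tfrac12 .
\]
The right-hand sides define a contraction of $\ell^\infty$. It preserves the closed set where $w_1\in[-0.7,0]$ and $w_j\in[-\frac13,\frac16]$ for $j\ne1$, so its fixed point lies in that set. Since $\gamma(a)<0$ exactly when $|a|>\frac12$, the function $\eps_1$ has the required bounds.
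\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $k_a$ be the odd kernel with $k_a(t)=(1+\eps_t(a))/(\pi t)$ for $t\geq1$. By \eqref{match} and oddness, $K(t,x)=\int k_a(t)\Lambda(x-ta)q(a)\,da$ on $\Z^2$. Proposition \ref{oneD} and Lemma \ref{rot} give $N_{2,p}\le h_p$.
\end{proof}

\section{A remainder term in Pichorides' inequality}\label{remainder}

\subsection{The inequality on the line}
For $x\in\R$ and $s\ge0$ let
\[
\cB(x,s)=|x|^p-s^p-ps^{p-1}(x-s)\ge0,\qquad\kappa=1-\frac p{2h_p}.
\]
The number $\kappa<1$ increases with $p$. It vanishes at $p=2$, where its derivative is $\frac\pi4-\frac12$, and it exceeds $\frac16$ for $p\ge4$. For $x,r\ge0$ put
\[
\Gamma(x,r)=\min_{s\ge0}\bigl(\kappa\cB(x,s)+\cB(s,r)\bigr).
\]
Bernoulli's inequality gives $\cB(x,s)\ge(x^{p/2}-s^{p/2})^2$ for $x,s\ge0$. Therefore
\begin{equation}\label{Gammalow}
\Gamma(x,r)\ge\tfrac\kappa2(x^{p/2}-r^{p/2})^2 .
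\end{equation}

The next lemma follows Pichorides' method of superharmonic majorants. Stability estimates of a related kind are due to Ba\~nuelos and Os\c{e}kowski \cite{BO}. We need a form that is effective both as $p\to2$ and as $p\to\infty$.

\begin{lemma}\label{pich}
For $F\in L^p(\R)$ and $G\in L^{p'}(\R)$,
\[
\brk{HF,G}\le\frac{h_p}p\int_\R\Bigl(|F|^p+(p-1)|G|^{p'}-\Gamma\bigl(|F|,|G|^{p'-1}\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
For $w\in\mathbb C$ let $V(w)=|w|^p\cos(p\min\{\theta,\pi/p\})$, where $\theta\in[0,\pi/2]$ is the angle between $w$ and the real axis. The function $V$ is $C^1$ and piecewise superharmonic, hence superharmonic. If $F\in C_c^\infty$, then $HF-iF$ extends to a bounded holomorphic function $\Psi$ on the upper half-plane, with $\Psi(z)=O(1/|z|)$. Thus
\[
\int V(\Psi(x))\frac{y^2}{x^2+y^2}\,dx\le\pi yV(\Psi(iy))\to0\qquad(y\to\infty).
\]
It follows that $\int V(HF-iF)\le0$, and by density this holds for all $F\in L^p$.

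Let $\beta=h_p\cos^{p-2}(\pi/(2p))$ and $W(x)=\beta V(1+ix/h_p)$ for $x\ge0$. Then $W(1)=0$ and $W'(1)=-p$. Almost everywhere,
\[
W''(x)\ge-\frac{\beta p(p-1)}{h_p^2}\Bigl|1+\frac{ix}{h_p}\Bigr|^{p-2}\ge-\frac{p(p-1)}{h_p}\max\{1,x\}^{p-2}.
\]
So $W(x)+p(x-1)$ is at least $-\cB(x,1)/h_p$ for $x\ge1$, and at least $-p(p-1)(1-x)^2/(2h_p)$ for $x\le1$. In the second case Taylor's formula gives $\cB(x,1)\ge(p-1)(1-x)^2$. Hence in both cases
\[
W(x)\ge-p(x-1)-\frac p{2h_p}\cB(x,1)=1-x^p+\kappa\cB(x,1).
\]
With $S=|HF|/h_p$, homogeneity now yields $\int\bigl(S^p+\kappa\cB(|F|,S)\bigr)\le\int|F|^p$. It remains to integrate the identity
\[
pS|G|=S^p+(p-1)|G|^{p'}-\cB(S,|G|^{p'-1}).\qedhere
\]
\end{proof}

\subsection{The inequality on the lattice}
Let $k_0(t)=\int_t^{t+1}H\mathbf 1_{[0,1]}$. This is the odd kernel obtained by testing $H$ on step functions. For $t\ge1$,
\[
\pi k_0(t)=\int\frac{\Lambda(y)}{t+y}\,dy=(t+1)\log(t+1)-2t\log t+(t-1)\log(t-1).
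\]
Symmetrizing the integral, and using $\sum_{t=1}^M\pi tk_0(t)=M(M+1)\log(1+1/M)$, we get
\begin{equation}\label{k0}
0\le\pi tk_0(t)-1\le t^{-2},\qquad\sum_{t\ge1}\bigl(\pi tk_0(t)-1\bigr)=\tfrac12 .
\end{equation}
Let $T_0$ be convolution with $K_0(t,x)=k_0(t)(\Lambda*q_t)(x)$, where $K_0(0,x)=0$. Apply Lemma \ref{pich} to step functions on each fiber and average by Lemma \ref{rot}. The result is
\begin{equation}\label{T0}
\brk{T_0f,g}\le\frac{h_p}p\sum_{\Z^d}\Bigl(|f|^p+(p-1)|g|^{p'}-\Gamma\bigl(|f|,|g|^{p'-1}\bigr)\Bigr).
\end{equation}

From now on $G(v)=|v|^{-d-1}$ for $v\in\Z^d\setminus\{0\}$, $G(0)=0$, and
\[
J=K-K_0,\qquad Lf(n)=\sum_vG(v)\bigl(f(n)-f(n-v)\bigr).
\]

\begin{lemma}\label{kernels}
There is $A\le d^{Cd}$ such that $2\|G\|_1\le A$ and $|J|,|LK|,|LK_0|\le AG$. Moreover, $\sum_n|n||J(n)|<\infty$ and $\|J\|_1\le\sigma_d+Cd\log d$.
\end{lemma}

\begin{proof}
Here $\lesssim$ hides factors of size at most $d^{Cd}$. Lattice sums are estimated dyadically, using that a ball of radius $r\ge1$ contains at most $(3r)^d$ lattice points.

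If $n=(t,x)$, $t\ne0$ and $y\in[-1,1]^{d-1}$, then $|n|\le(1+\sqrt d)|(t,x+y)|$. Taylor's formula therefore gives $|\Lambda*q_t-q_t|(x)\lesssim t^2|n|^{-d-3}$. With \eqref{k0},
\begin{equation}\label{Jbound}
|J(t,x)|\lesssim|t|^{-1}|n|^{-d-1}.
\end{equation}
Since $\sum_x|n|^{-d}\lesssim1/|t|$, the first moment of $J$ is finite. Also, for some $M\le d^{Cd}$ the layers $|t|>M$ contribute at most $1$ to $\|J\|_1$. The other layers contribute at most $2\sum_{t\le M}(e_t+3/(\pi t))\le\sigma_d+Cd\log d$.

The kernels $LK$ and $LK_0$ are odd, so let $n\ne0$. Pairing $v$ with $-v$, the terms of $LK(n)$ with $|v|<|n|/2$ total
\[
\lesssim|n|^{-d-2}\sum_{|v|<|n|/2}|v|^2G(v)\lesssim G(n).
\]
Since $K$ is odd,
\[
\Bigl|\sum_{|w|\le|n|/2}G(n-w)K(w)\Bigr|\lesssim|n|^{-d-2}\sum_{|w|\le|n|/2}|w||K(w)|\lesssim G(n).
\]
What remains of $LK(n)$ is $\lesssim|n|^{-d}\sum_{|v|\ge|n|/2}G(v)\lesssim G(n)$. Finally $(G*G)(n)\lesssim G(n)$, so \eqref{Jbound} gives $|LJ(n)|\lesssim G(n)$.
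\end{proof}

\subsection{Extremizing sequences}
In the next two sections $(f,g)$ runs through a sequence with
\[
\|f\|_p=\|g\|_{p'}=1,\qquad\brk{Tf,g}\to N .
\]
We may assume that $g$ has no zeros. Pairing $Tf/N+g^{\brk{p'-1}}$ with $g$ shows that its norm tends to $2$. By uniform convexity, $\|Tf-Ng^{\brk{p'-1}}\|_p\to0$. Likewise $\|T^*g-Nf^{\brk{p-1}}\|_{p'}\to0$. The operator $L$ is bounded and commutes with $T$, so along the sequence
\begin{equation}\label{EL}
\brk{LTf,g}=N\brk{Lg^{\brk{p'-1}},g}+o(1)=N\brk{Lf,f^{\brk{p-1}}}+o(1).
\end{equation}

\section{Large exponents}\label{large}

\subsection{The upper bound}

\begin{lemma}\label{slack}
There is an absolute constant $C_1\ge1$ with the following property. Let $p\ge4$, $x\ge0$ and $\varrho\ge x^p$, and put $S=\varrho-x^p+\Gamma(x,1)$ and $\delta=\varrho-x^p+\cB(x,1)$. Then
\[
\varrho\le C_1(1+S),\qquad\min\{\delta,1\}\le C_1S,\qquad\delta\le C_1e^S .
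\]
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma(x,1)$. By \eqref{Gammalow}, $(x^{p/2}-1)^2\le12\Gamma$, which gives the first inequality. If $x^p\ge\frac12$, then $\cB(x,1)\le x^p-1-\log x^p\le C(x^{p/2}-1)^2$. So $\delta\le CS$ and we are done.

Let $x^p<\frac12$. Then $S\ge1/C$ and $\delta\le S+p(1-x)$, so it suffices to prove $p(1-x)\le Ce^\Gamma$. The minimum defining $\Gamma$ is attained at some $s\in[x,1]$. Put $u=p(1-s)$. Then $\cB(s,1)=s^p-1+u$ and $\cB(x,s)\ge ps^p(s-x)-s^p$, whence
\[
\Gamma\ge u-1+\tfrac16\,ps^p(s-x).
\]
If $u\ge\log p$, then $p(1-x)\le p\le e^{\Gamma+1}$. Otherwise $s^p\ge e^{-u-u^2/p}\ge e^{-u-1}$, and
\[
p(1-x)=u+p(s-x)\le\Gamma+1+6(\Gamma+1-u)e^{u+1}\le7e^{\Gamma+1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{upper}
For $d\ge2$ and $p\ge2$,
\[
N\le h_p+\bigl(\sigma_d-\tfrac2\pi\log p+Cd\log d\bigr)_+ .
\]
\end{proposition}

\begin{proof}
Let $A$ be as in Lemma \ref{kernels}. Put $\eta=3A^3/p$ and $\eta_0=1/(8C_1+8)$. If $\eta>\eta_0$, then $\log p\le Cd\log d$, and the claim follows from $N\le h_p+\|J\|_1$. So assume $\eta\le\eta_0$.

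The operator $I-A^{-2}L$ is convolution with a symmetric probability kernel $P$. Let $D=J+A^{-2}L(K+K_0)$. This kernel is odd, $|D|\le p\eta P$, and $\|D\|_1\le\|J\|_1+1$. Moreover,
\[
(I+A^{-2}L)Tf=T_0(P*f)+D*f .
\]
Pair this with $g$ and use \eqref{T0} and \eqref{EL}. We obtain
\begin{equation}\label{basic}
N+N\cE\le h_p-\frac{h_p}p\sum_nS(n)+\brk{D*f,g}+o(1),
\end{equation}
where
\[
\cE=A^{-2}\brk{Lg^{\brk{p'-1}},g},\qquad S=P*|f|^p-|P*f|^p+\Gamma\bigl(|P*f|,|g|^{p'-1}\bigr).
\]
Let $\omega(n)$ be the $P$-measure of the set of $v$ with $g(n)g(n-v)<0$. Then
\[
\cE=\frac12\sum_{n,v}P(v)\bigl(g(n)^{\brk{p'-1}}-g(n-v)^{\brk{p'-1}}\bigr)\bigl(g(n)-g(n-v)\bigr)\ge\frac12\sum_n\omega(n)|g(n)|^{p'} .
\]
Since $D$ has sum zero, $\brk{D*f,g}=\sum_nU(n)$, where
\[
U=g\,(D*f)-\tfrac1pD*\bigl(f^{\brk p}\sign g\bigr).
\]
We claim that at every $n$
\begin{equation}\label{pointwise}
|U|\le\frac{h_p}pS+\Bigl(\frac\omega2+E\Bigr)|g|^{p'},\qquad E=\bigl(\|D\|_1+\tfrac2\pi\log\eta+C\bigr)_+ .
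\end{equation}
Given this, \eqref{basic} and $N\ge1$ yield $N\le h_p+E$. The proposition then follows from Lemma \ref{kernels}.

To prove \eqref{pointwise}, fix $n$. Both sides scale alike under $(f,g)\mapsto(\pm sf,\pm s^{p-1}g)$. We may therefore assume $g(n)=1$ and $x:=P*f(n)\ge0$. Put
\[
X_v=f(n-v),\qquad\tau_v=\sign g(n-v),\qquad\varrho=\sum_vP(v)|X_v|^p .
\]
Then $S(n)$ is the number $S$ of Lemma \ref{slack}, and $\sum_vP(v)\cB(X_v,1)=\delta$. Also
\[
U(n)=\sum_vD(v)\phi_v,\qquad\phi_v=X_v-\tfrac1p\tau_vX_v^{\brk p}.
\]
The quantity $p\phi_v-(p-1)$ equals $-\cB(X_v,1)$ if $\tau_vX_v\ge0$, and $2|X_v|^p-\cB(X_v,1)$ otherwise. For $X<0$ we have $|X|^p\le\cB(X,1)$. For $X\ge0$ we have $X^p\le2+2\cB(X,1)$. Hence
\[
|p\phi_v-(p-1)|\le3\cB(X_v,1)+4\cdot\mathbf 1_{\{\tau_v=-1\}} .
\]
In addition, $|\phi_v|\le1+\frac2p|X_v|^p$. Using $\sum D=0$ and $|D|\le p\eta P$, we get two bounds:
\begin{equation}\label{two}
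|U(n)|\le\eta(3\delta+4\omega),\qquad|U(n)|\le\|D\|_1+2\eta\varrho .
\end{equation}

Suppose $\eta\delta\le\eta_0$. Then $3\eta\delta\le3\eta_0\min\{\delta,1\}\le S/2$. Since $h_p/p\ge\frac12$ and $4\eta\le\frac12$, the first bound in \eqref{two} gives \eqref{pointwise}.

Suppose $\eta\delta>\eta_0$. Then $S\ge\log(1/\eta)-C$ by Lemma \ref{slack}. Since $h_p/p\ge\frac2\pi-\frac1p\ge\frac2\pi-\eta$, the second bound gives
\[
|U(n)|-\frac{h_p}pS\le\|D\|_1+2C_1\eta-\Bigl(\frac2\pi-(2C_1+1)\eta\Bigr)S\le\|D\|_1+\frac2\pi\log\eta+C .
\]
This completes the proof of \eqref{pointwise}.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Proposition \ref{upper} gives \eqref{equal}. Together with Lemma \ref{mass} it gives the upper bound in \eqref{uniform}.

We use two lower bounds. First, duality, interpolation and \eqref{axis} give
\begin{equation}\label{low1}
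N\ge N_{d,2}\ge m(\pi/2,0)\ge2(e_1-e_3).
\end{equation}
The right-hand side is at least $0.99\sigma_d$ by \eqref{decay}, and is $(1-o(1))\sigma_d$ by Lemma \ref{mass}.

Second, let $k(t)=\sum_xK(t,x)$. Testing $T$ on products of a function of $t$ with the indicator of a large cube in $\Z^{d-1}$ shows that $N$ is at least the norm of convolution with $k$ on $\ell^p(\Z)$. In particular $N\ge\|k\|_{p'}$. Pair $k$ with the sequence $|t|^{1-p'}\sign t$, $t\neq0$, whose $\ell^p$-norm is $(2\zeta(p'))^{1/p}$. We have $p-1\le\zeta(p')\le p$, and $\sum e_t\log t\le Ce_1$ by \eqref{decay}. Since $h_p\le2p/\pi$, we obtain
\begin{equation}\label{low2}
N\ge\frac{\frac2\pi(p-1)+2\sum_te_tt^{1-p'}}{(2p)^{1/p}}
\ge h_p+\sigma_d-\frac2\pi\log p-C-C\sigma_d\frac{\log p}p .
\end{equation}
The lower bound in \eqref{uniform} follows from \eqref{low1} when $p\le\sqrt{\sigma_d}$. Otherwise it follows from \eqref{low2} and $N\ge h_p$.

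Finally, assume the condition in \eqref{strict} with a sufficiently large constant; it forces $\sigma_d$ to be large. If $p\le\sigma_d$, then $N\ge0.99\sigma_d>h_p$. If $\sigma_d<p\le\sigma_d^2$, the negative terms in \eqref{low2} total $O(\log\sigma_d)$, which is less than $\sigma_d$. If $p>\sigma_d^2$, the last term in \eqref{low2} is bounded, and again $N>h_p$.
\end{proof}

\section{Exponents near two}\label{near2}

Here we compare $\brk{D*f,g}$, for an odd kernel $D$, with the same form evaluated at $f^{\brk{p/2}}$ and $g^{\brk{p'/2}}$, which lie in $\ell^2$. For $\zeta=(a,b)$ and $\tilde\zeta=(\tilde a,\tilde b)$ in $\R^2$ put $\rho(\zeta)=\bigl||a|-|b|\bigr|$ and
\[
e(\zeta,\tilde\zeta)=a^{\brk{2/p}}\tilde b^{\brk{2/p'}}-\tilde a^{\brk{2/p}}b^{\brk{2/p'}}-(a\tilde b-\tilde ab)-\Bigl(1-\frac2p\Bigr)(\tilde a\tilde b-ab).
\]

\begin{lemma}\label{twopoint}
Let $\eta>0$. If $\alpha=p-2>0$ is small enough, then for all $\zeta,\tilde\zeta$
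\[
|e(\zeta,\tilde\zeta)|\le\eta\bigl(|\zeta-\tilde\zeta|^2+\alpha\rho(\zeta)^2+\alpha\rho(\tilde\zeta)^2\bigr).
\]
\end{lemma}

\begin{proof}
The function $e$ is antisymmetric and homogeneous of degree $2$, so assume $|\tilde\zeta|\le|\zeta|=1$. Put $r=|\zeta-\tilde\zeta|$ and $\rho=\rho(\zeta)$. We have $e=0$ at $p=2$. The derivative $\partial_pe$ is jointly continuous and vanishes when $\zeta=\tilde\zeta$. So for $p\le3$ we have $|e|\le\alpha\chi(r)$, where $\chi$ is bounded and nondecreasing and $\chi(0+)=0$. Fix $r_0\in(0,\frac14]$ with $\chi(r_0)\le\eta/16$. If $r\ge r_0$, the claim holds for small $\alpha$. If $r<r_0$ and $\rho\ge\frac14$, it holds by the choice of $r_0$.

In the remaining case all four coordinates have modulus at least $\frac14$. There the first two derivatives of $e$ in $(\zeta,\tilde\zeta)$ are $O(\alpha)$. At a point with $\tilde\zeta=\zeta$ and $|a|=|b|$, the differential of $e$ in $\tilde\zeta$ is
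\[
\Bigl(\frac2{p'}-1\Bigr)a\,d\tilde b+\Bigl(1-\frac2p\Bigr)b\,d\tilde a-\Bigl(1-\frac2p\Bigr)(a\,d\tilde b+b\,d\tilde a)=0 .
\]
Taylor's formula gives $|e|\le C\alpha(\rho r+r^2)\le\eta\alpha\rho^2+C\alpha(1+1/\eta)r^2$, which suffices for small $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
If $d\ge12$, then $N_{d,p}\ge N_{d,2}>1$ by Lemma \ref{mult}, while $h_p\to1$ as $p\to2$.

Let $d\le11$. Lemma \ref{mult} covers $p=2$, so let $\alpha=p-2>0$. The multiplier of $L$ is $\psi(\xi)=\sum_vG(v)(1-\cos v\cdot\xi)$, which is comparable to $|\xi|$ on $[-\pi,\pi]^d$. By Lemma \ref{kernels}, the function $m_J(\xi)=\sum_nJ(n)\sin(n\cdot\xi)$ is $C^1$. By symmetry, \eqref{et} and \eqref{k0},
\[
m_J(\xi)=-\frac{1-\lambda_d}\pi\,\xi_1+o(|\xi|).
\]
Since $\lambda_d<1$, there is $\eps>0$ such that $m_J\le-\eps\psi$ on the set $\{|\xi|<\eps,\ \xi_1\ge|\xi|/2\}$. Lemma \ref{mult} shows that $m\le1$ everywhere. It also shows that $\sup m<1$ off this set: use $m=\xi_1/|\xi|+O(|\xi_1|)$ for small $\xi_1>0$, and \eqref{axis} otherwise. Hence $m_J+\eps\psi\le M\psi(1-m)$ for a large constant $M$. As $m$ and $m_J$ are odd,
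\begin{equation}\label{gap}
|m_J+M\psi m|\le(M-\eps)\psi .
\end{equation}
The constants $\eps$ and $M$ do not depend on $p$.

Let $D=J+MLK$. Then $(I+ML)Tf=T_0f+D*f$ and $|D|\le CG$. For the extremizing sequence put
\[
a=f^{\brk{p/2}},\qquad b=g^{\brk{p'/2}},\qquad\zeta=(a,b),\qquad Y=\sum_n\rho(\zeta(n))^2,
\]
\[
Q=\tfrac12\bigl(\brk{La,a}+\brk{Lb,b}\bigr)=\tfrac14\sum_{n,v}G(v)|\zeta(n)-\zeta(n+v)|^2 .
\]
Parseval's identity and \eqref{gap} give $\brk{D*a,b}\le(M-\eps)Q$. Since $D$ is odd and $ab\in\ell^1$, Lemma \ref{twopoint} gives
\[
\brk{D*f,g}-\brk{D*a,b}=\tfrac12\sum_{n,v}D(v)\,e\bigl(\zeta(n),\zeta(n+v)\bigr)\le C\eta(Q+\alpha Y).
\]
By \eqref{T0} and \eqref{Gammalow}, $\brk{T_0f,g}\le h_p-\kappa Y/4\le h_p-\alpha Y/20$ for small $\alpha$.

For $r\in\{p,p'\}$ and real $x,y$, the Cauchy--Schwarz inequality gives the Stroock--Varopoulos bound
\[
(x-y)\bigl(x^{\brk{r-1}}-y^{\brk{r-1}}\bigr)\ge\frac4{pp'}\bigl(x^{\brk{r/2}}-y^{\brk{r/2}}\bigr)^2 .
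\]
With \eqref{EL} and $N\ge1$, it yields $\brk{LTf,g}\ge\frac4{pp'}Q+o(1)$. Combining these estimates,
\[
N\le h_p-\Bigl(\frac1{20}-C\eta\Bigr)\alpha Y-\Bigl(\eps-C\eta-M\Bigl(1-\frac4{pp'}\Bigr)\Bigr)Q+o(1).
\]
Choose first $\eta$ and then $\alpha$ so small that both coefficients in parentheses are positive. Then $N\le h_p$.
\end{proof}

For $3\le d\le11$ we have shown that $N_{d,p}=h_p$ when $p$ is near $1$, $2$ or $\infty$. We have not been able to treat the remaining exponents. We expect that the obstruction at $p=2$ is the only one.

\begin{conjecture}\label{conj}
The equality $N_{d,p}=h_p$ holds for all $1<p<\infty$ if and only if $d\le11$.
\end{conjecture}

Theorem \ref{main} proves the ``only if'' part and the case $d=2$. The case $d=1$ is the theorem of \cite{BK}.

\end{document}
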